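\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb,mathrsfs}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Ca}{\mathscr C}
\newcommand{\et}{\textup{\'et}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}

\title[One-cycles and the prime $p$]{The $p$-adic integral Tate conjecture for one-cycles on separably rationally connected varieties}
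\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective separably rationally connected variety of dimension $d$ over an algebraically closed field of characteristic $p>0$. We prove the integral Tate conjecture for one-cycles on $X$ at the prime $p$: rational curves generate $H^{2d-2}(X,\ZZ_p(d-1))$ and $H^{2d-2}_{\crys}(X/W)$, torsion included. We also prove that $H^2(X,\OO_X)=0$.
\end{abstract}

\maketitle

\section{Introduction}

The integral Hodge conjecture for one-cycles on uniruled threefolds was proved by Voisin in \cite{Vo06}. Using a theorem of Schoen \cite{Sch}, she showed in \cite{Vo13} that for rationally connected varieties of any dimension it would follow from the Tate conjecture for surfaces over finite fields. Tian and Xu \cite{TX} have recently given an unconditional proof. They also establish the $\ell$-adic counterpart for separably rationally connected varieties over any algebraically closed field, for every prime $\ell$ different from the characteristic. In this paper we treat the remaining prime.

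Let $k$ be an algebraically closed field of characteristic $p>0$, with ring of Witt vectors $W$. Throughout, $X$ is a smooth projective connected $k$-variety of dimension $d\geq 1$ which is \emph{separably rationally connected}. By a rational curve we mean a morphism $f:\PP^1\to X$, and the hypothesis says that some rational curve is \emph{very free}, that is, $f^*T_X$ is ample. Put
$$H^i(X,\ZZ/p^r(j))=H^{i-j}_{\et}(X,W_r\Omega^j_{X,\log}),\qquad H^i(X,\ZZ_p(j))=\varprojlim_r H^i(X,\ZZ/p^r(j)).$$
For $j=1$ the first group is the flat cohomology group $H^i(X,\mu_{p^r})$. A rational curve $f$ has a class $f_*(1)$ in $H^{2d-2}(X,\ZZ_p(d-1))$ and in $H^{2d-2}_{\crys}(X/W)$ (see \cite{Gr} and \cite{Be}).

Our principal result is the following one.

\begin{thm}\label{I1} {\rm (Theorem \ref{tate})}
The classes of rational curves generate the group $H^{2d-2}(X,\ZZ/p^r(d-1))$ for every $r\geq1$, the $\ZZ_p$-module $H^{2d-2}(X,\ZZ_p(d-1))$, and the $W$-module $H^{2d-2}_{\crys}(X/W)$.
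\end{thm}

It rests on a dual statement.

\begin{thm}\label{I2} {\rm (Theorem \ref{detect})}
A class in $H^2(X,\mu_{p^r})$ which vanishes on every rational curve is zero.
\end{thm}

Together with \cite{TX}, this has a consequence in which no cohomology appears. The $\ell$-adic results alone give it only after inverting $p$.

\begin{thm}\label{I3} {\rm (Corollary \ref{perfect})}
Every homomorphism $\Pic(X)\to\ZZ$ is given by intersection with an integral linear combination of rational curves.
\end{thm}

In characteristic zero, Hodge symmetry shows that $H^i(X,\OO_X)=0$ for all $i>0$. It is not available in characteristic $p$, where the case $i=1$ is due to Biswas and dos Santos \cite{BdS} and to Gounelas \cite{Go}. To pass from Theorem \ref{I2} to Theorem \ref{I1} we need the case $i=2$, and we must exclude continuous families of classes in flat cohomology.

\begin{thm}\label{I4} {\rm (Theorem \ref{ordinary} and Theorem \ref{h02})}
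One has
$$H^2(X,\OO_X)=0\qquad\text{and}\qquad H^2(X,\mu_p)\otimes_{\FF_p}k\xrightarrow{\ \sim\ }H^1(X,\Omega^1_X).$$
The groups $H^2(X,\mu_{p^r})$ and $H^3(X,\mu_{p^r})$ are finite for all $r\geq 1$.
\end{thm}

Separability cannot be dropped from any of these statements. For $p\equiv3 \pmod 4$ the Fermat quartic surface is unirational \cite{Sh}, but it is a K3 surface whose N\'eron--Severi lattice has rank $22$ and discriminant divisible by $p$ (see \cite{Ar}).

From \cite{TX} we take the idea of varying the source curve in moduli and applying proper base change on a space of stable maps. The descent argument with two-gons in \S\ref{s5} is also theirs. Their proof moves a cyclic cover of degree $\ell$ from one type of cusp of a modular curve to another. For $\ell=p$ we use locally exact differential forms instead, and the key point is that they suffice to detect $H^1(X,\Omega^1_X)$ (Proposition \ref{crit1}).

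For $\ell\neq p$, Tian and Xu also prove that the Griffiths group of one-cycles vanishes. They obtain the integral Tate conjecture over finite fields, and the cohomological form of Colliot-Th\'el\`ene's local-global principle over global function fields when a smooth model exists. We do not prove the $p$-primary parts of these three statements. Our ground field is algebraically closed, and we have no result on the kernel of the cycle class map.

We use the following conventions. A curve is smooth, projective and connected unless we say otherwise, and nodal curves are projective and connected. A morphism $f:C\to X$ from a nodal curve is called \emph{unobstructed} if $H^1(C,f^*T_X)=0$. Schemes of morphisms are smooth over their base at such points \cite[II.1.7]{Ko}. Every point of $X$ lies on a very free curve, and $H^0(X,\Omega^j_X)=0$ for $j>0$ (see \cite[IV.3.8, IV.3.9]{Ko}). On a smooth variety, $B^j\subset Z^j\subset\Omega^j$ are the sheaves of locally exact and of closed forms, $\Ca$ is the Cartier operator, $q:\Omega^1\to\Omega^1/B^1$ is the projection, and $\nu=\Omega^1_{\log}$. One has exact sequences of \'etale sheaves (see \cite[Chapter 0, \S2]{Il})
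\begin{gather}
0\to\Omega^j\xrightarrow{\Ca^{-1}}\Omega^j/B^j\xrightarrow{d}B^{j+1}\to0,\label{cartier}\\
0\to\nu\to Z^1\xrightarrow{1-\Ca}\Omega^1\to0,\qquad
0\to\nu\to\Omega^1\xrightarrow{q-\Ca^{-1}}\Omega^1/B^1\to0.\label{log}
\end{gather}
For $j>0$, sequence \eqref{cartier} gives $H^0(X,\Omega^j/B^j)=0$. Hence the maps
\begin{equation}\label{inj}
H^1(X,B^j)\to H^1(X,\Omega^j)\qquad\text{and}\qquad H^2(X,\mu_p)=H^1(X,\nu)\to H^1(X,\Omega^1)
\end{equation}
are injective.

In \S\ref{s2} we give two criteria for a class in Hodge cohomology to vanish. They are applied to the Cartier operator in \S\ref{s3}. Theorem \ref{I2} is proved in \S\ref{s4}, and the vanishing of $H^2(X,\OO_X)$ in \S\ref{s5}. Theorems \ref{I1} and \ref{I3} are deduced in \S\ref{s6}.

\section{Hodge cohomology along curves}\label{s2}

Let $f:C\to X$ be a morphism from a curve and let $\xi\in H^1(X,\Omega^j_X)$. In this section $f^*\xi$ denotes the class in $H^1(C,f^*\Omega^j_X)$. For $u\in H^0(C,\Lambda^jf^*T_X\otimes\omega_C)$ we put
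$$\langle\xi,u\rangle=\tr(f^*\xi\cup u)\in k.$$
By Serre duality, $f^*\xi=0$ if and only if $\langle\xi,u\rangle=0$ for all $u$.

The first lemma allows us to assume that $f^*T_X$ is as positive as we wish. Its proof uses the smoothing of combs of Koll\'ar, Miyaoka and Mori (see \cite[II.7]{Ko}).

\begin{lem}\label{comb}
Let $\xi\in H^1(X,\Omega^j_X)$ with $j\geq1$, and let $M$ be a line bundle on a curve $C$. Suppose that $f^*\xi=0$ for every $f:C\to X$ such that $H^1(C,f^*T_X\otimes M)=0$. Then $f^*\xi=0$ for every $f:C\to X$.
\end{lem}

\begin{proof}
Fix $f$ and put $e=h^1(C,f^*T_X)$. Choose $N\geq1$ such that
$$H^1(C,f^*T_X\otimes M(\Delta))=0\qquad\text{and}\qquad H^0(C,f^*\Omega^j_X(-\Delta))=0$$
for every divisor $\Delta$ of degree at least $N$. Put $m=N+e$ and choose distinct points $c_1,\dots,c_m$ on $C$. Let $\mathcal Y\to\mathbb A^m$ be the blow-up of $C\times\mathbb A^m$ along the centres $\{c_i\}\times\{t_i=0\}$. This is a flat family of nodal curves. Its fibre $Y_0$ at the origin consists of $C$ and a copy of $\PP^1$, called a tooth, attached at each $c_i$. Extend $f$ to a morphism $h:Y_0\to X$ which is very free on each tooth. Then $h^1(Y_0,h^*T_X)=e$.

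By \cite[II.1.7]{Ko}, the relative scheme of morphisms from $\mathcal Y$ to $X$ has a component $V$ through $[h]$ of dimension at least $h^0(Y_0,h^*T_X)-e+m$. The fibre of $V$ over the origin has dimension at most $h^0(Y_0,h^*T_X)$ at $[h]$. So the image of $V$ in $\mathbb A^m$ has dimension at least $N$, and the set $I$ of indices $i$ such that $t_i$ is not identically zero on $V$ has at least $N$ elements. Take a smooth connected affine curve $(T,0)\to(V,[h])$ on which no $t_i$ with $i\in I$ vanishes identically. Pull $\mathcal Y$ back to $T$ and remove the teeth with $i\notin I$, which persist along $T$. We get a flat family $\mathcal Y'\to T$ and a morphism $h':\mathcal Y'\to X$. The general fibre is $C$, and the special fibre $Y_0'$ is the union of $C$ and the teeth indexed by $I$.

Put $\Delta=\sum_{i\in I}c_i$. The strict transform $\sigma_i$ of $\{c_i\}\times T$ is a section which meets the $i$-th tooth away from the node. Let $\mathcal L$ be the pull-back of $M(\Delta)$ to $\mathcal Y'$, twisted by $-\sum_{i\in I}\sigma_i$. It restricts to $M$ on the general fibre, to $M(\Delta)$ on $C\subset Y_0'$, and to $\OO(-1)$ on each tooth. Since $H^1(\PP^1,h^*T_X(-2))=0$ on each tooth, we have $H^1(Y_0',h^*T_X\otimes\mathcal L)=0$. By semicontinuity and the hypothesis, $h_t'^*\xi=0$ for general $t\in T$.

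Let $0\to\Omega^j_X\to\mathcal F\to\OO_X\to0$ be the extension with class $\xi$. Then $h_t'^*\mathcal F$ has a nonzero section for general $t$, so $h^*\mathcal F$ has a nonzero section $s$ on $Y_0'$. A section of $h^*\Omega^j_X$ on $Y_0'$ vanishes on the teeth, hence on $\Delta$, hence everywhere. Therefore $s$ maps to a nonzero constant in $\OO_{Y_0'}$. Thus the extension splits on $C$, and $f^*\xi=0$.
\end{proof}

\begin{lem}\label{testcurve}
There are a curve $C$, two forms $\eta_1,\eta_2\in H^0(C,B^1)$ without common zero, and a morphism $f_0:C\to X$ such that $f_0^*:H^1(X,\Omega^j_X)\to H^1(C,f_0^*\Omega^j_X)$ is injective for $j=1,2$.
\end{lem}

\begin{proof}
Let $E$ be a supersingular elliptic curve, so that its invariant differential is locally exact. Embed $Y=X\times E\times E$ in a projective space and put $n=\dim Y$. Let $C\subset Y$ be the intersection of $n-1$ general hypersurfaces of large degree $m$. It is smooth and connected. Let $f_0$ be its projection to $X$.

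Let $\mathcal E$ be the pull-back of $\Omega^j_X$ to $Y$. The map $H^1(X,\Omega^j_X)\to H^1(Y,\mathcal E)$ is injective because $Y\to X$ has a section. Serre duality and Serre vanishing give $H^i(Y,\mathcal E(-im))=0$ for $1\leq i\leq n-1$. By the Koszul complex, $H^1(Y,\mathcal E)\to H^1(C,\mathcal E|_C)$ is injective.

If $C\to E\times E$ is ramified at $y\in Y$, then the $n-1$ equations vanish at $y$, and the $(n-1)\times(n-2)$ matrix of their derivatives along $X$ has rank less than $n-2$ there. For given $y$ this condition has codimension $(n-1)+2>n$. So $C\to E\times E$ is unramified, and we take for $\eta_1,\eta_2$ the pull-backs of the invariant differentials of the two factors.
\end{proof}

\begin{prop}\label{crit1}
Let $\alpha\in H^1(X,\Omega^1_X)$. Suppose that $\langle\alpha,v\otimes\eta\rangle=0$ for every curve $C$, every unobstructed $f:C\to X$, every $v\in H^0(C,f^*T_X)$ and every $\eta\in H^0(C,B^1)$. Then $\alpha=0$.
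\end{prop}

\begin{proof}
Take $C,\eta_1,\eta_2,f_0$ as in Lemma \ref{testcurve}. Let $f:C\to X$ satisfy $H^1(C,f^*T_X\otimes\omega_C^{-1})=0$. Then $f$ is unobstructed, since $\omega_C$ has a nonzero section. Tensoring the exact sequence
$$0\to\omega_C^{-1}\to\OO_C^{\oplus2}\xrightarrow{(\eta_1,\eta_2)}\omega_C\to0$$
with $f^*T_X$, we see that every section of $f^*T_X\otimes\omega_C$ has the form $v_1\otimes\eta_1+v_2\otimes\eta_2$. Hence $f^*\alpha=0$. By Lemma \ref{comb} we get $f_0^*\alpha=0$, and so $\alpha=0$.
\end{proof}

Call a vector bundle on a curve of genus $g$ \emph{positive} if it is a quotient of a direct sum of line bundles of degree at least $2g+1$. Such a bundle is globally generated and has no $H^1$.

\begin{lem}\label{mult}
If $A$ and $A'$ are positive, then $H^0(A)\otimes H^0(A')\to H^0(A\otimes A')$ is surjective.
\end{lem}

\begin{proof}
Let $K_A$ be the kernel of $H^0(A)\otimes\OO\to A$. As $H^1(A')=0$, the assertion is equivalent to $H^1(K_A\otimes A')=0$. Since $H^1$ is right exact on a curve, we may assume that $A'$ is a line bundle of degree at least $2g+1$. By symmetry we may then assume the same of $A$. This case is \cite[Theorem 6]{Mu}.
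\end{proof}

In the second criterion, $df$ is viewed as a section of $f^*T_X\otimes\omega_C$.

\begin{prop}\label{crit2}
Let $\gamma\in H^1(X,\Omega^2_X)$. Suppose that $\langle\gamma,df\wedge w\rangle=0$ for every curve $C$, every unobstructed $f:C\to X$ and every $w\in H^0(C,f^*T_X)$. Then $\gamma=0$.
\end{prop}

\begin{proof}
Take $C$ as in Lemma \ref{testcurve}, of genus $g$, and let $F:C'\to C$ be the $k$-linear Frobenius morphism with target $C$. Consider the vector bundles $A=F_*\OO_{C'}$ and $B=F_*B^1_{C'}$ on $C$. Multiplication followed by the trace $F_*\omega_{C'}\to\omega_C$, which is the Cartier operator, gives a map $B\otimes A\to\omega_C$. It is surjective, as one sees on $dz\otimes z^{p-1}$ for a local coordinate $z$. Let $K$ be its kernel.

Choose a line bundle $L$ such that $L$, $L\otimes A$, $L\otimes B$, $L^2\otimes K$ and $L^2\otimes\omega_C$ are positive, and a line bundle $M$ of degree $-\deg L-g-1$. By Lemmas \ref{comb} and \ref{testcurve}, it is enough to prove that $f^*\gamma=0$ when $\mathcal V=f^*T_X$ satisfies $H^1(\mathcal V\otimes M)=0$. For each $c\in C$ there is a nonzero map $M\to L^{-1}(-c)$, so $H^1(\mathcal V\otimes L^{-1}(-c))=0$. Thus $\mathcal V$ is a quotient of a sum of copies of $L$. It follows that $\mathcal V'=\ker(\mathcal V^{\otimes2}\to\Lambda^2\mathcal V)$, which is locally generated by the tensors $x\otimes x$, is a quotient of a sum of copies of $L^2$. Hence the bundles
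\begin{equation}\label{pos}
\mathcal V,\qquad\mathcal V\otimes A,\qquad\mathcal V\otimes B,\qquad\mathcal V^{\otimes2}\otimes K,\qquad\mathcal V'\otimes\omega_C
\end{equation}
are positive. In particular $h_0=f\circ F$ is unobstructed.

Let $v,w\in H^0(C',F^*\mathcal V)=H^0(C,\mathcal V\otimes A)$. Choose a family of unobstructed morphisms $h_t:C'\to X$ over a smooth affine curve with local parameter $t$, which passes through $h_0$ with tangent vector $v$. After shrinking the base, $w$ extends to a family of sections $w_t$ of $h_t^*T_X$. Since $dh_0=0$, we can write $dh_t=t\,u_t$. In local coordinates on $X$ one finds $u_0=\nabla v$, where $\nabla=1\otimes d:\mathcal V\otimes A\to\mathcal V\otimes B$. The regular function $t\mapsto\langle\gamma,u_t\wedge w_t\rangle$ vanishes for $t\neq0$ by hypothesis. So
$$\langle\gamma,\nabla v\wedge w\rangle=0 .$$

The map $\nabla$ is surjective with kernel $\mathcal V$, so it is surjective on global sections. By the projection formula for $F$, the form $\langle\gamma,-\rangle$ therefore vanishes on the image of the composite
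\begin{multline*}
H^0(\mathcal V\otimes B)\otimes H^0(\mathcal V\otimes A)\to H^0(\mathcal V^{\otimes2}\otimes B\otimes A)\\
\to H^0(\mathcal V^{\otimes2}\otimes\omega_C)\to H^0(\Lambda^2\mathcal V\otimes\omega_C).
\end{multline*}
The first arrow is surjective by Lemma \ref{mult}. The other two are surjective because the last two bundles in \eqref{pos} have no $H^1$. Hence $f^*\gamma=0$.
\end{proof}

\section{The Cartier operator in low degrees}\label{s3}

In this section the hypotheses of Propositions \ref{crit1} and \ref{crit2} are checked on complete families of curves.

\begin{definition}
A \emph{test surface} is a morphism $S\to X$, where $S$ is obtained from a product of two curves by successive blow-ups of points.
\end{definition}

Let $f:C\to X$ be unobstructed and let $v\in H^0(C,f^*T_X)$. Choose a smooth affine curve mapping to $\Hom(C,X)$ through $[f]$ with tangent vector $v$, and let $\Gamma$ be its completion. Resolving $C\times\Gamma\dashrightarrow X$ gives a test surface $S$ which contains $C$ as a fibre. Restriction to this fibre defines a linear form
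$$H^1(S,\Omega^2_S)\to H^1(C,\Omega^2_S|_C)\cong k.$$
For $\alpha\in H^1(X,\Omega^1)$, $\gamma\in H^1(X,\Omega^2)$ and $\eta\in H^0(C,\omega_C)$, it sends
\begin{equation}\label{fibre}
\alpha|_S\wedge\eta\longmapsto\pm\langle\alpha,v\otimes\eta\rangle,\qquad
\gamma|_S\longmapsto\pm\langle\gamma,df\wedge v\rangle .
\end{equation}

\begin{lem}\label{surface}
Let $S$ be a test surface.

(1) The map $d:H^1(S,\Omega^1/B^1)\to H^1(S,\Omega^2)$ is zero.

(2) The map $q:H^2(S,\Omega^1)\to H^2(S,\Omega^1/B^1)$ is injective.
\end{lem}

\begin{proof}
On a smooth projective connected variety of dimension $n$, the map $H^n(\Omega^n)\to H^n(\Omega^n/B^n)$ is surjective. Both spaces have dimension one by \eqref{cartier}, so it is bijective. Equivalently,
\begin{equation}\label{top}
H^n(B^n)\to H^n(\Omega^n)\quad\text{is zero.}
\end{equation}

(1) Let $\theta\in H^1(S,\Omega^1/B^1)$. By Serre duality and the above, it suffices to show that $d\theta\cup\xi$ vanishes in $H^2(S,\Omega^2/B^2)$ for every $\xi\in H^1(S,\OO)$. For a local function $a$ and a local $1$-form $\vartheta$ one has $a\,d\vartheta\equiv\vartheta\wedge da$ modulo $B^2$. So this class is the cup product of $\theta$ and $d\xi\in H^1(S,Z^1)$ under the pairing $\Omega^1/B^1\times Z^1\to\Omega^2/B^2$. Now $\xi$ is a sum of classes pulled back from the two curves. On a curve $Z^1=\Omega^1$, and $d:H^1(\OO)\to H^1(\Omega^1)$ is zero by \eqref{top}. Hence $d\xi=0$ in $H^1(S,Z^1)$.

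(2) An element $c$ of the kernel comes from $H^2(S,B^1)$. Every global $1$-form $\eta$ on $S$ is a sum of forms pulled back from curves, so it is closed. Thus $c\wedge\eta$ comes from $H^2(S,B^2)$, and it is zero by \eqref{top}. Serre duality gives $c=0$.
\end{proof}

Let $\partial:H^1(B^2)\to H^2(\Omega^1)$ be the coboundary of \eqref{cartier}. Let $N\subset H^2(X,\Omega^1)$ be the subspace of classes which vanish in $H^2(S,\Omega^1_S)$ for every test surface $S$.

\begin{lem}\label{partial}
If $\gamma\in H^1(X,B^2)$ and $\partial\gamma\in N$, then $\gamma=0$.
\end{lem}

\begin{proof}
On a test surface we have $\partial(\gamma|_S)=0$, so $\gamma|_S$ comes from $H^1(S,\Omega^1/B^1)$. It vanishes in $H^1(S,\Omega^2)$ by Lemma \ref{surface}(1). By \eqref{fibre} and Proposition \ref{crit2}, the image of $\gamma$ in $H^1(X,\Omega^2)$ is zero. We conclude by \eqref{inj}.
\end{proof}

We can now describe the flat cohomology of $X$ in degrees $2$ and $3$.

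\begin{thm}\label{ordinary}
(1) One has $H^1(X,B^1)=0$.

(2) The map $H^2(X,\mu_p)\otimes_{\FF_p}k\to H^1(X,\Omega^1)$ is an isomorphism.

(3) The groups $H^2(X,\mu_{p^r})$ and $H^3(X,\mu_{p^r})$ are finite for all $r\geq1$.
\end{thm}

\begin{proof}
(1) Let $\alpha\in H^1(X,B^1)$. Take $C,f,v,\eta$ as in Proposition \ref{crit1}, and let $S$ be a test surface attached to $v$. Since $\eta$ is locally exact, the rule $da\mapsto a\eta$ defines a map of sheaves $B^1\to\Omega^1/B^1$ on $S$; on a curve this is Raynaud's pairing \cite{Ra}. Let $\theta$ be the image of $\alpha|_S$ under this map. Then $\alpha|_S\wedge\eta=d\theta$, which is zero in $H^1(S,\Omega^2)$ by Lemma \ref{surface}(1). So $\langle\alpha,v\otimes\eta\rangle=0$ by \eqref{fibre}. Proposition \ref{crit1} and \eqref{inj} give $\alpha=0$.

(2) Consider the two maps
$$q,\ \Ca^{-1}:H^1(X,\Omega^1)\to H^1(X,\Omega^1/B^1).$$
The first is linear and the second is $p$-linear. The second is bijective, because $H^0(X,B^2)=0$ and $\partial$ is injective by Lemma \ref{partial}. So the two spaces have the same dimension. The map $q$ is injective by (1), hence bijective. Thus $\varphi=q^{-1}\Ca^{-1}$ is a $p$-linear automorphism of $H^1(X,\Omega^1)$. Its group of fixed vectors is $H^1(X,\nu)$ by \eqref{log} and \eqref{inj}. Since $k$ is algebraically closed, the fixed vectors form an $\FF_p$-structure on $H^1(X,\Omega^1)$.

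(3) By d\'evissage we may assume $r=1$, and $H^2(X,\mu_p)$ is finite by (2). As $1-\varphi$ is surjective, \eqref{log} identifies $H^3(X,\mu_p)=H^2(X,\nu)$ with
$$G=\ker\big(q-\Ca^{-1}:H^2(X,\Omega^1)\to H^2(X,\Omega^1/B^1)\big).$$
A linear map and a $p$-linear map between finite-dimensional spaces agree on only finitely many vectors as soon as one of them is injective. Indeed, after composing with a left inverse of that one, such vectors are fixed by a $p$-linear or $p^{-1}$-linear endomorphism.

The kernel of $\Ca^{-1}$ on $H^2(X,\Omega^1)$ is the image of $\partial$, so $\Ca^{-1}$ is injective on $N$ by Lemma \ref{partial}. Hence $G\cap N$ is finite. By Lemma \ref{surface}(2), the image of $G$ in $H^2(S,\Omega^1)$ is finite for each test surface $S$. Finitely many test surfaces suffice to cut out $N$, so $G$ is finite.
\end{proof}

\section{Flat cohomology and rational curves}\label{s4}

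We begin with a construction which will serve again in \S\ref{s5}. Let $C_0$ and $C_1$ be stable $n$-pointed nodal curves of the same genus $g$. Since $\overline{\mathcal M}_{g,n}$ is proper and irreducible, there are a curve $T$ and a family of stable pointed curves $\mathcal C\to T$ having $C_0$ and $C_1$ as fibres over two points $t_0$ and $t_1$. Fix an ample line bundle on $X$ and an integer $e$. The stack $\overline{\mathcal M}_{g,n}(X,e)$ of stable maps of degree $e$ is a proper algebraic stack with finite diagonal \cite[\S2]{AO}. Using the stabilization of the source, put
$$\mathcal M=\overline{\mathcal M}_{g,n}(X,e)\times_{\overline{\mathcal M}_{g,n}}T .$$
Let $H$ be the $T$-scheme of unobstructed morphisms of degree $e$ from the fibres of $\mathcal C$ to $X$. It is smooth and of finite type over $T$, and it maps to $\mathcal M$. Let $R$ be the henselization of $\OO_{T,t_0}$ and let $K$ be its fraction field.

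\begin{lem}\label{transport}
(1) Let $\mathcal N\subset\mathcal M$ be a closed substack and let $\mathcal F$ be an \'etale sheaf of sets on $\mathcal N_R$. Every section of $\mathcal F$ over the fibre $\mathcal N_{t_0}$ extends to $\mathcal N_R$.

(2) Let $U\subset T$ be an open neighbourhood of $t_1$. If a finite morphism $D\to H_U$ has a section over $H_K$, then it has a section over $H_{t_1}$.
\end{lem}

\begin{proof}
(1) By \cite[Theorem 2.7]{EHKV} there is a finite surjection $P\to\mathcal N_R$ from a scheme. Both $P$ and $P\times_{\mathcal N_R}P$ are proper $R$-schemes. On each of them, restriction of sections to the closed fibre is bijective by proper base change \cite[XII, 5.1]{SGA4}. Sections of \'etale sheaves descend along finite surjections \cite[VIII, \S9]{SGA4}, and the claim follows.

(2) The section is defined over a finite extension of $k(T)$. Let $U'$ be the normalization of $U$ in this extension. Then $H_{U'}$ is smooth over $U'$, so it is normal and its generic fibre is dense. The closure of the section is finite and birational over $H_{U'}$, hence is a section. Restrict it to a point of $U'$ above $t_1$.
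\end{proof}

From now on, $\alpha\in H^2(X,\mu_p)=H^1(X,\nu)$ is a class which vanishes on every rational curve. By \eqref{log}, there is an affine open cover $(U_i)$ of $X$ on which the image of $\alpha$ in $H^1(X,Z^1)$ is represented by a cocycle of closed forms $\alpha_{ij}$ with
\begin{equation}\label{cocycle}
\alpha_{ij}-\Ca\alpha_{ij}=\beta_j-\beta_i,\qquad\beta_i\in\Omega^1(U_i).
\end{equation}

Let $\pi:\mathcal Y\to P$ be a family of nodal curves of genus $g$ over a $k$-scheme, with relative dualizing sheaf $\omega$, and let $f:\mathcal Y\to X$ be a morphism. We pull back $1$-forms on $X$ to sections of $\omega$. The trace of $f^*\alpha$ is a function $\deg_\alpha$ on $P$. Its value at a geometric point is the sum of the degrees of $\alpha$ on the normalized components of the fibre, and so it lies in $\FF_p$. If $P$ is reduced, $\deg_\alpha$ is therefore locally constant. In particular $\alpha$ has degree zero on rational curves over every extension of $k$.

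Let $\mathcal Y^{(p)}$ be the pull-back of $\mathcal Y$ by the Frobenius of $P$, and write $s^{(p)}$ for the pull-back of a local section $s$ of $\omega$. The relative Cartier operator
$$\Ca_{\mathcal Y/P}:F_{\mathcal Y/P*}\,\omega\to\omega^{(p)}$$
is $\OO_P$-linear and commutes with base change. It extends across a node $xy=t$, where it sends $x^a\,dx/x$ to $(x^{a/p}\,dx/x)^{(p)}$ if $p\mid a$ and to $0$ otherwise, and similarly for $y$. For a closed form $\vartheta$ on an open subset of $X$ one has $\Ca_{\mathcal Y/P}(f^*\vartheta)=(f^*\Ca\vartheta)^{(p)}$.

\begin{definition}\label{conn}
Assume that $\deg_\alpha=0$ on $P$. A \emph{connection} along $f$ is a family of sections $s_i\in\omega(f^{-1}U_i)$ such that $s_j-s_i=f^*\alpha_{ij}$. It is \emph{flat} if
\begin{equation}\label{flat}
s_i^{(p)}-\Ca_{\mathcal Y/P}(s_i)-(f^*\beta_i)^{(p)}=0\qquad\text{for all } i .
\end{equation}
We denote by $D$ the functor of flat connections on the category of $P$-schemes.
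\end{definition}

When $\alpha$ is the class of a line bundle and $\pi$ is smooth, these are the relative connections of $p$-curvature zero on its pull-back.

\begin{lem}\label{D}
Assume that $P$ is noetherian and that $\deg_\alpha=0$ on $P$.

(1) The functor $D$ is represented by a finite $P$-scheme. It is \'etale near every point where all components of the geometric fibre of $\pi$ are rational.

(2) If all components of all geometric fibres are rational, then $D\to P$ has a canonical section, compatible with base change.
\end{lem}

\begin{proof}
(1) The trace identifies $R^1\pi_*\omega$ with $\OO_P$. So connections exist locally on $P$, and they form a torsor under the vector bundle $\pi_*\omega$ of rank $g$. By \eqref{cocycle}, the left-hand sides of \eqref{flat} glue to a section of $(\pi_*\omega)^{(p)}$. In local affine coordinates $x_1,\dots,x_g$ on the torsor, \eqref{flat} thus reads
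$$x_a^p=\sum_bm_{ab}x_b+c_a\qquad(1\leq a\leq g),$$
where $(m_{ab})$ is the matrix of the Cartier operator. These equations define a finite $P$-scheme, which is \'etale where the matrix is invertible. If the components of a fibre are rational, then the sections of $\omega$ with residues in $\FF_p$ are fixed by the Cartier operator and span $H^0(\omega)$. So the matrix is invertible there.

(2) Consider a geometric fibre. On each normalized component $\PP^1$ the class $\alpha$ has degree zero, so there is a unique connection by regular forms. It is flat, because $\PP^1$ has no nonzero global $1$-form. Regular forms on the normalization are sections of the dualizing sheaf. We thus obtain a distinguished point in each geometric fibre of $D\to P$.

These points are compatible with specialization. To see this, we may assume that $P$ is the spectrum of a discrete valuation ring, and that the nodes of the generic fibre and their branches are rational. Normalizing $\mathcal Y$ along the closures of these nodes gives a disjoint union of families of nodal curves of genus zero. On each of them the dualizing sheaf has no sections and $\deg_\alpha=0$, so there is exactly one connection. By uniqueness, it induces the distinguished connection on both fibres. Together these connections give a connection on $\mathcal Y$, which is flat because it is so generically. It joins the two distinguished points.

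By (1), $D$ is \'etale-locally a disjoint union of copies of $P$. The copy which contains the distinguished point does not change under specialization, so it is locally constant. This gives the section.
\end{proof}

We come to the central result of the paper.

\begin{thm}\label{detect}
Let $r\geq1$. If $\alpha\in H^2(X,\mu_{p^r})$ satisfies $f^*\alpha=0$ for every $f:\PP^1\to X$, then $\alpha=0$.
\end{thm}

\begin{proof}
Suppose first that $r=1$. By \eqref{inj}, it suffices to check the hypothesis of Proposition \ref{crit1} for the image of $\alpha$ in $H^1(X,\Omega^1)$. So let $f:C\to X$ be unobstructed, let $v\in H^0(C,f^*T_X)$ and let $\eta\in H^0(C,B^1)$. We may assume that $C$ has genus $g\geq1$.

Step 1. We construct a flat connection along the first-order deformation of $f$ given by $v$. Mark a point on $C$, and apply the construction above with $C_1=C$, with $C_0$ a pointed irreducible rational curve with $g$ nodes, and with $e$ the degree of $f$.

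Let $\mathcal N$ be the open and closed substack of $\mathcal M_{\rm red}$ on which $\deg_\alpha=0$. The source of a stable map over $t_0$ has only rational components. So the complement of $\mathcal N$ does not meet the fibre over $t_0$. Being proper, it lies over finitely many points of $T$. Since $H$ is smooth over $T$, it maps to $\mathcal N$.

Flat connections define a finite morphism $D\to\mathcal N$. By Lemma \ref{D}(1) and properness it is \'etale over $\mathcal N_R$, and by Lemma \ref{D}(2) it has a section over $\mathcal N_{t_0}$. The two parts of Lemma \ref{transport} give first a section over $\mathcal N_R$, and then a section over $H_{t_1}$. Hence there is a flat connection $(s_i)$ along the deformation
$$f_\varepsilon:C\times\Spec k[\varepsilon]/(\varepsilon^2)\to X$$
with tangent vector $v$.

Step 2. Write $s_i=s_i^0+\varepsilon s_i^1$. Since $\alpha_{ij}$ is closed, its pull-back as a relative form is
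$$f_\varepsilon^*\alpha_{ij}=f^*\alpha_{ij}+\varepsilon\,d(\alpha_{ij}(v)).$$
Therefore $s_j^1-s_i^1=d(\alpha_{ij}(v))$. The operation $s\mapsto s^{(p)}$ kills $\varepsilon$, whereas the relative Cartier operator is $\varepsilon$-linear. So the coefficient of $\varepsilon$ in \eqref{flat} shows that $\Ca s_i^1=0$, that is, $s_i^1$ is a section of $B^1$.

It follows that the class $c\in H^1(C,\OO_C)$ of the cocycle $\alpha_{ij}(v)$ maps to zero in $H^1(C,B^1)$. By the exact sequence
\begin{equation}\label{frob}
0\to\OO\xrightarrow{a\mapsto a^p}\OO\xrightarrow{d}B^1\to0,
\end{equation}
the class $c$ is represented by a cocycle of $p$-th powers. As $\eta$ is locally exact, $c\cup\eta$ comes from $H^1(C,B^1)$. Thus $\langle\alpha,v\otimes\eta\rangle=\tr(c\cup\eta)=0$ by \eqref{top}. This proves the case $r=1$.

Step 3. Let $r>1$. By induction, $\alpha$ maps to zero in $H^2(X,\mu_{p^{r-1}})$, so it comes from a class $\alpha'\in H^2(X,\mu_p)$. The map $H^2(\PP^1,\mu_p)\to H^2(\PP^1,\mu_{p^r})$ is injective. Hence $\alpha'$ vanishes on every rational curve, and $\alpha'=0$.
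\end{proof}

\section{Vanishing of $H^2(X,\OO_X)$}\label{s5}

Theorem \ref{ordinary}(1) disposes of the part of $H^2(X,\OO_X)$ on which Frobenius is nilpotent. For the other part we follow the method of \cite{TX}, with a supersingular elliptic curve in place of their second cusp. We need one of their results.

\begin{prop}\label{cover} {\rm (\cite[Proposition 3.2]{TX})}
Let $x\in X(k)$. There are a smooth integral variety $V$ and a family $h:\PP^1\times V\to X$ of very free curves with $h(0,-)=x$, such that $h(\infty,-):V\to X$ is smooth and surjective with geometrically integral generic fibre.
\end{prop}

\begin{thm}\label{h02}
One has $H^2_{\et}(X,\FF_p)=0$ and $H^2(X,\OO_X)=0$.
\end{thm}

\begin{proof}
Let $\kappa\in H^2_{\et}(X,\FF_p)$, and let $\mathcal G$ be a gerbe with class $\kappa$. Take $V$ and $h$ as in Proposition \ref{cover}, and put $Q=V\times_XV$. Let $C_1$ be the two-gon obtained by gluing two copies of $\PP^1$ at $0$ and at $\infty$. The two pull-backs of $h$ define a morphism $\Phi:C_1\times Q\to X$. It is a family of unobstructed morphisms, since $H^1(\PP^1,f^*T_X(-2))=0$ for very free $f$. They all have the same degree $e$.

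Step 1. We show that $\Phi^*\kappa=0$. For a family of nodal curves $\pi:\mathcal Y\to P$, proper base change and the Artin--Schreier sequence give $R^2\pi_*\FF_p=0$. So, given $f:\mathcal Y\to X$, the sheaf $\mathcal T$ on $P$ of isomorphism classes of objects of $f^*\mathcal G$ is a torsor under $R^1\pi_*\FF_p$. Its formation commutes with base change. By the Leray spectral sequence, it has a section if and only if $f^*\kappa$ comes from $H^2_{\et}(P,\FF_p)$.

Mark a point on each component of $C_1$. Apply the construction of \S\ref{s4} to $C_1$ and to a supersingular elliptic curve $C_0$ with two marked points. The source of a stable map over $t_0$ consists of $C_0$ and trees of rational curves, so it has no $H^1$ with coefficients in $\FF_p$. Hence $\mathcal T$ has a unique section over $\mathcal M_{t_0}$. By Lemma \ref{transport}(1), it has a section over $H_K$.

Let $U\subset T$ be the open set over which Frobenius is bijective on $H^1(\mathcal C_t,\OO)$. It contains $t_1$. Over $H_U$ the sheaf $R^1\pi_*\FF_p$ is locally constant, so $\mathcal T$ is a finite \'etale cover there. By Lemma \ref{transport}(2), it has a section over $H_{t_1}$, and hence over $Q$. Thus $\Phi^*\kappa$ comes from $Q$. It vanishes on $\{0\}\times Q$, where $\Phi$ is constant, so it is zero.

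Step 2. Fix an object $s_0$ of $\mathcal G$ at $x$. For any $k$-scheme $P$, restriction from $\PP^1\times P$ to $\{0\}\times P$ is bijective on cohomology with coefficients in $\FF_p$. So $h^*\mathcal G$ has an object $s$ whose restriction to $\{0\}\times V$ is isomorphic to the constant object $s_0$. This property determines $s$ up to isomorphism, also after base change. Let $s_\infty\in\mathcal G(V)$ be its restriction to $\{\infty\}\times V$.

By Step 1, $\Phi^*\mathcal G$ has an object. After twisting it by a torsor pulled back from $Q$, we may assume that it is isomorphic to $s_0$ on $\{0\}\times Q$. Its restrictions to the two copies of $\PP^1\times Q$ are then isomorphic to the two pull-backs of $s$. At $\infty$ we get an isomorphism $\psi:{\rm pr}_1^*s_\infty\to{\rm pr}_2^*s_\infty$ over $Q$.

The automorphism $\psi_{13}^{-1}\psi_{23}\psi_{12}$ is a locally constant function $V\times_XV\times_XV\to\FF_p$. This scheme is smooth over $X$ with integral generic fibre, so it is connected and the function is a constant $c$. Changing $\psi$ by $-c$ makes it a descent datum. Hence $\mathcal G$ has an object over $X$, and $\kappa=0$.

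Step 3. By \eqref{frob} and Theorem \ref{ordinary}(1), Frobenius is injective on $H^2(X,\OO_X)$, hence bijective. So this space is spanned by fixed vectors. By the Artin--Schreier sequence these come from $H^2_{\et}(X,\FF_p)=0$.
\end{proof}

\section{The cycle class maps}\label{s6}

We recall Milne's duality \cite[Theorem 1.11]{Mi}. The group $H^i_{\et}(X,W_r\Omega^j_{\log})$ is the group of $k$-points of a perfect group scheme, which is an extension of a finite group $D^{i,j}$ by a connected unipotent group $U^{i,j}$. The groups $U^{i,j}$ and $U^{d+1-i,d-j}$ are dual to each other, so that one is zero if and only if the other is. Cup product and trace induce a perfect pairing $D^{i,j}\times D^{d-i,d-j}\to\ZZ/p^r$.

\begin{thm}\label{tate}
The classes of rational curves generate

(1) the group $H^{2d-2}(X,\ZZ/p^r(d-1))$, for every $r\geq1$;

(2) the $\ZZ_p$-module $H^{2d-2}(X,\ZZ_p(d-1))$;

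(3) the $W$-module $H^{2d-2}_{\crys}(X/W)$.
\end{thm}

\begin{proof}
(1) Theorem \ref{ordinary}(3) gives $U^{1,1}=U^{2,1}=0$, and hence $U^{d-1,d-1}=0$. So
$$H^2(X,\mu_{p^r})\times H^{2d-2}(X,\ZZ/p^r(d-1))\to\ZZ/p^r$$
is a perfect pairing of finite groups. By the projection formula, its value on $(\alpha,f_*(1))$ is $f^*\alpha\in H^2(\PP^1,\mu_{p^r})=\ZZ/p^r$. By Theorem \ref{detect}, the subgroup generated by rational curves has trivial annihilator.

(2) This group is Pontryagin dual to $\varinjlim_rH^2(X,\mu_{p^r})$. The $p$-torsion of the latter is a quotient of the finite group $H^2(X,\mu_p)$. So $H^{2d-2}(X,\ZZ_p(d-1))$ is a finitely generated $\ZZ_p$-module, and its submodules are closed. The submodule generated by rational curves is dense by (1).

(3) By Theorems \ref{ordinary} and \ref{detect}, restriction to finitely many rational curves gives an injection $H^2(X,\mu_p)\to\FF_p^m$. Tensoring with $k$ and using Theorem \ref{ordinary}(2), we see that a class in $H^1(X,\Omega^1)$ of degree zero on all rational curves is zero.

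Let $a\in H^2_{\dR}(X/k)$ have degree zero on all rational curves. Since $H^2(X,\OO_X)=0$, it lifts to $\mathbb H^2(X,\Omega^{\geq1})$. Since $H^0(X,\Omega^2)=0$, this group injects into $H^1(X,\Omega^1)$. Both maps preserve degrees on curves, so $a=0$. By Poincar\'e duality, the classes of rational curves span $H^{2d-2}_{\dR}(X/k)$. They lie in the image of the injection
$$H^{2d-2}_{\crys}(X/W)/p\hookrightarrow H^{2d-2}_{\dR}(X/k),$$
so they span its source. Nakayama's lemma finishes the proof.
\end{proof}

\begin{cor}\label{perfect}
Every homomorphism $\Pic(X)\to\ZZ$ is given by intersection with an integral linear combination of rational curves. In particular, if $\Pic(X)=\ZZ\cdot L$, then the $L$-degrees of the rational curves on $X$ have greatest common divisor $1$.
\end{cor}

\begin{proof}
Let $\Lambda$ be the N\'eron--Severi group modulo torsion, so that $\Hom(\Pic(X),\ZZ)=\Hom(\Lambda,\ZZ)$. Suppose that the rational curves generate a proper subgroup. Then there are a prime $\ell$ and a line bundle $L$, nonzero in $\Lambda/\ell$, whose degree on every rational curve is divisible by $\ell$. By the Kummer sequence, $L$ defines a nonzero class in $H^2(X,\mu_\ell)$ which vanishes on all rational curves. For $\ell\neq p$ no such class exists by \cite[Theorem 1.6]{TX}, and for $\ell=p$ none exists by Theorem \ref{detect}.
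\end{proof}

\end{document}
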